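\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\mathrm{la}}
\newcommand{\bG}{\mathbf G}
\newcommand{\Nbar}{\overline N}
\newcommand{\Pbar}{\overline P}
\newcommand{\Tbar}{\overline\Theta}

\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\title{On the non-existence of infinitesimal characters}
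\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\parindent0mm
\parskip5pt

Let $\bG$ be a connected reductive group over $\Qp$, put $G:=\bG(\Qp)$, and let $\g$ be its Lie algebra. Let $E$ be a finite extension of $\Qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. Recall that a continuous representation $\Pi$ of $G$ on an $E$-Banach space is \textit{admissible} if its dual $\Pi'$ is finitely generated over $\OO[[H]][1/p]$ for a compact open subgroup $H$. Subrepresentations will always be closed. Passage to the locally analytic vectors $\Pi^{\la}$ is exact, and the dual of $\Pi^{\la}$ is $D(H,E)\otimes_{\OO[[H]]}\Pi'$ \cite[Thm.~7.1]{ST}. The centre $Z(\g)$ of $U(\g\otimes E)$ acts on $\Pi^{\la}$. One says that $\Pi$ \textit{has an infinitesimal character} if it acts by scalars, and that $\Pi$ is \textit{$Z(\g)$-finite} if an ideal of finite codimension acts by zero.

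Dospinescu and Schraen \cite{DS} conjectured that every absolutely irreducible admissible $\Pi$ has an infinitesimal character. This problem, and the question whether $\Pi^{\la}$ has finite length, are recorded in \cite[\S1.2]{DPS1}, at which time the conjecture was undecided for every group other than a torus. It holds for unitary representations of $\GL_2(\Qp)$ \cite{Dos}. Fu \cite{Fu} has since answered both questions negatively for the unit group of the quaternion algebra over $\Qp$.

In this note we decide both questions for every $\bG$. We show that \textit{if $\bG$ is not a torus, then over some $E$ the group $G$ has an absolutely irreducible admissible Banach representation $\Pi$ which is not $Z(\g)$-finite}. Such a $\Pi$ has no infinitesimal character, and $\Pi^{\la}$ has infinite length. Thus the conjecture holds for $\bG$ if and only if $\bG$ is a torus (Corollary~\ref{final}).

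It will be convenient to call a non-zero admissible Banach representation $\Omega$ over $\Qp$ \textit{nowhere finite} if, for every $E$, no non-zero subrepresentation of $\Omega\otimes E$ is $Z(\g)$-finite. Our task is to construct such representations.

In rank one we use the method of Emerton and Pa\v sk\=unas \cite{EP}, which goes back to \cite{Pas} and \cite{BP}: the group is an amalgam, so it acts on any pair of injective representations of the two vertex stabilizers which have been identified over the edge stabilizer. In \cite{EP} the identification is chosen so as to extend a given representation. We choose it to be far from integral, and prescribe its leading terms. These force on every subrepresentation a behaviour modulo $\varpi$ which $Z(\g)$-finiteness forbids.

Three other ingredients have sources which should be named. The passage from $Z(\g)$ to supports modulo $\varpi$ in Section~2 follows \cite{AW}, \cite{DPS2} and \cite{Sor}. For anisotropic groups we adapt the Moore determinant argument of \cite{AWZ} and \cite{Ard} from two-sided ideals to annihilators of vectors; compare also \cite{Chai}. In higher rank we use parabolic induction and, as in \cite{AH}, functions supported on the big cell.

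\section{Reduction modulo $\varpi$}

In this section $G$ may be any $p$-adic analytic group, of dimension $d$.

If $x_1,\dots,x_d$ is a basis of $\g$ and $b\gg0$, then the $p^bx_i$ span the Lie lattice of a uniform open subgroup $H$ \cite{DDMS}. We put $H_n:=H^{p^n}$ and $u_i:=\exp(p^bx_i)-1$, and write $\mm_H$ for the maximal ideal of $\F[[H]]$. The ordered monomials $u^\alpha$ form a topological basis of $\OO[[H]]$, and those of degree at least $n$ span $\mm_H^n$ topologically. We have $\gr\F[[H]]=\F[X_1,\dots,X_d]$, where $X_i$ is the symbol of $u_i$. The \textit{support} and \textit{dimension} of a finitely generated $\F[[H]]$-module are those of its graded module for any good filtration. The support can only shrink on passing to a subquotient.

\begin{lemma}\label{AR}
Let $\pi\to\pi'$ be a surjection of admissible smooth representations of $H$ over $\OO/\varpi^e$, and let $\mathfrak M$ be the maximal ideal of $\OO[[H]]$. There is a constant $c$ such that, for all $n$, the image of $\pi[\mathfrak M^{n+c}]$ contains $\pi'[\mathfrak M^n]$, and the image of $\pi^{H_{n+c}}$ contains $(\pi')^{H_n}$.
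\end{lemma}
\begin{proof}
The first claim is dual to the Artin--Rees lemma. It implies the second, since there is a $c_0$ such that $\tau^{H_n}\subset\tau[\mathfrak M^{p^{n+c_0}}]$ and $\tau[\mathfrak M^{p^n}]\subset\tau^{H_{n+c_0}}$ for every smooth $\tau$ over $\OO/\varpi^e$. Indeed, $(\OO/\varpi^e)[H/H_n]$ has Loewy length at most $edp^n$, and $g^{p^{n+e}}-1$ is divisible by $(g-1)^{p^n}$ modulo $p^e$.
\end{proof}

For $\rho\in p^{\mathbb Q}$ less than and close to $1$, let $D_\rho$ be the completion of $D(H,E)$ for the norm $\|\sum c_\alpha u^\alpha\|=\max|c_\alpha|\rho^{|\alpha|}$. This norm is multiplicative, and $\gr D_\rho=(\gr E)[X_1,\dots,X_d]$ \cite[\S4]{ST}. The next lemma is a form of \cite[Prop.~5.1]{Sor}.

\begin{lemma}\label{basis}
Let $V=\OO[[H]]^s/J$ be $\OO$-flat, and give $V/\varpi V$ and $D_\rho\otimes V$ the quotient filtrations. If $\rho$ is close enough to $1$, then $\gr(D_\rho\otimes V)=\gr E\otimes_\F\gr(V/\varpi V)$.
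\end{lemma}
\begin{proof}
Choose $\mu_1,\dots,\mu_a\in J$ such that the symbols $\sigma_i$ of their reductions generate $\gr(J/\varpi J)$. The $\mu_i$ generate $J$, and for $\rho$ close to $1$ the symbol of $\mu_i$ in $\gr D_\rho^s$ is again $\sigma_i$.

Fix finitely many homogeneous generators of the module of relations among the $\sigma_i$. Each is the leading term of a relation among the $\mu_i$ modulo $\varpi$. As $J\cap\varpi\OO[[H]]^s=\varpi J$, this lifts to a relation among the $\mu_i$ themselves, which has the same leading term in $\gr D_\rho$ once $\rho$ is close to $1$. Since $\gr D_\rho$ is flat over $\F[X_1,\dots,X_d]$, every homogeneous relation among the $\sigma_i$ over $\gr D_\rho$ therefore lifts. Hence the $\sigma_i$ generate $\gr(D_\rho J)$.
\end{proof}

Let $\mathcal N\subset S(\g)$ be the ideal generated by the homogeneous $\g$-invariants of positive degree. When $\g$ is semisimple it cuts out the nilpotent cone.

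\begin{prop}\label{casimir}
Let $\Pi$ be a $Z(\g)$-finite admissible Banach representation of $G$, and let $\Theta$ be an open bounded lattice in $\Pi$ stable under an open subgroup. Suppose that $\mathcal N$ contains a homogeneous $F\in\Zp[x_1,\dots,x_d]$ which is congruent modulo $p$ to a power of $x_i$. Then, for $b\gg0$, the support of $(\Theta/\varpi\Theta)^\vee$ lies in $\{X_i=0\}$.
\end{prop}
\begin{proof}
Put $V:=\Hom_\OO(\Theta,\OO)$. Some ideal $\mathfrak a\subset Z(\g)$ of finite codimension kills $D(H,E)\otimes V$. Being central, it also kills $D_\rho\otimes V$. Every homogeneous invariant of positive degree has a power which is the top degree term of an element of $\mathfrak a$. So, after replacing $F$ by a power, of degree $n$ say, there is an $R\in U(\g\otimes E)\mathfrak a$ whose top degree term is $F$.

Choose $\rho$ such that $|1/j|\rho^j$ attains its maximum $\tau$ at a single $j$. Each $p^bx_l=\log(1+u_l)$ then has norm $\tau$, and its symbol is a unit times $X_l^j$. As $\rho\to1$ we have $\tau\to\infty$, so the terms of $R$ of degree less than $n$ become negligible, and the symbol of $R$ is a unit times $X_i^{jn}$. This symbol kills $\gr(D_\rho\otimes V)$, and we conclude by Lemma~\ref{basis}.
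\end{proof}

We will use the conclusion as follows. If a finitely generated $\F[[H]]$-module $Q$ is supported in $\{X_i=0\}$, then for some $n$ we have
\stepcounter{subsection}
\begin{equation}\label{nilp}
u_i^nQ\subset\mm_H^{n+1}Q,\qquad\text{and dually}\qquad u_i^n\cdot Q^\vee[\mm_H^{n+1}]=0 .
\end{equation}

\section{Fixed vectors}

In this section $G$ is a compact $p$-adic analytic group whose Lie algebra $\g$ is simple, and $x\in\g$ is non-zero. A vector is \textit{$x$-fixed} if it is fixed by $\exp(p^sx)$ for $s\gg0$. Modules are finitely generated. We write $V\sim V'$ if $V$ and $V'$ are isomorphic in the quotient category by the finite-dimensional modules. An infinite-dimensional module is \textit{just infinite} if its non-zero submodules all have finite codimension. By noetherianity, every infinite-dimensional module has a just infinite quotient.

\begin{lemma}\label{step}
Let $\Gamma$ be an open pro-$p$ subgroup of $G$, and let $V$ be a just infinite $\F[[\Gamma]]$-module containing an $x$-fixed vector $v\neq0$. Then $V\sim\Ind_{\Gamma'}^\Gamma V'$, where $\Gamma'$ is a proper open subgroup and $V'$ is a just infinite $\F[[\Gamma']]$-module containing a non-zero $x$-fixed vector.
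\end{lemma}
\begin{proof}
We may assume that $v$ generates $V$. Let $J\subset\F[[\Gamma]]$ be its annihilator. The $\Zp$-span of the elements $y(g):=x-\Ad(g)x$, for $g\in\Gamma$, is bounded, non-zero and stable under $\Ad\Gamma$. It is thus a lattice $\mathfrak u$, as $\g$ is simple. After multiplying $x$ by a power of $p$, we may assume that $U:=\exp\mathfrak u$ is a uniform open normal subgroup of $\Gamma$.

Let $V_1$ be a just infinite $U$-quotient of $V$. Then $V$ embeds in a finite sum of $\Gamma$-conjugates of $V_1$. So in the quotient category for $U$ it is semisimple, and $\Gamma$ permutes its simple constituents $\tau$ transitively. Let $V_\tau$ be the quotient of $V$ by the largest $U$-submodule in which $\tau$ does not occur. The map $V\to\bigoplus_\tau V_\tau$ is injective with finite-dimensional cokernel. Choose $\tau$ such that $v$ has non-zero image in $V_\tau$, and let $\Gamma'$ be its stabilizer. Then $\bigoplus V_\tau=\Ind_{\Gamma'}^\Gamma V_\tau$. The $\Gamma'$-module $V_\tau$ is simple in the quotient category and has no non-zero finite-dimensional submodule, so it is just infinite. If $\Gamma'\neq\Gamma$ we are done.

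Suppose then that there is only one $\tau$, and let $\mathfrak p$ be a minimal prime of the support of $V$ over $\F[[U]]$. The elements of $\F[[U]]$ whose symbol is not in $\mathfrak p$ form an Ore set $\Sigma$. The module $\Sigma^{-1}V$ has a separated filtration, whose graded module is the homogeneous localization of $\gr V$ at $\mathfrak p$ \cite[\S4]{AWZ}. This graded module is killed by $\mathfrak p^e$ for some $e$. Every non-zero $U$-submodule of $V$ has $\tau$ as a constituent, so $V$ embeds in $\Sigma^{-1}V$. Let $\nu$ be the degree function of the filtration; thus $\nu\geq n$ on $\mm_U^nV$.

Choose a basis $x_1,\dots,x_d$ of $\mathfrak u$ such that $X_{r+1},\dots,X_d\in\mathfrak p$, while $X_1,\dots,X_r$ are $\F_p$-linearly independent modulo $\mathfrak p$. Since $V$ is infinite-dimensional, $r\geq1$. Write $y(g)\equiv\sum\phi_i(g)x_i\pmod p$, with $\phi_i:\Gamma\to\F_p$ locally constant. We claim that $\phi_1J\subset J$, where functions multiply measures in the usual way.

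Let $\mu\in J$ and put $v_i:=(\phi_i\mu)v$. For $m\gg0$ the element $\gamma_m:=\exp(p^mx)$ fixes $v$, so $\gamma_mgv=c_m(g)gv$, where $c_m(g):=\gamma_mg\gamma_m^{-1}g^{-1}$. The Campbell--Hausdorff formula gives $c_m(g)\in\exp(p^my(g))U_{m+1}$ for all $g\in\Gamma$ and $m\gg0$. Hence
$$c_m(g)\equiv1+\sum_{i=1}^d\phi_i(g)u_i^{p^m}\pmod{\mm_U^{2p^m}},\qquad u_i=\exp(x_i)-1 .$$
From $\gamma_m\mu v=\mu v=0$ we obtain $\sum_{i}u_i^{p^m}v_i\in\mm_U^{2p^m}V$. If $i>r$, then $u_i^e$ raises $\nu$ by at least $e+1$. Therefore
$$\nu\Bigl(\sum_{i\leq r}u_i^{p^m}v_i\Bigr)\geq p^m+\lfloor p^m/e\rfloor .$$
Suppose that $\nu_0:=\min_{i\leq r}\nu(v_i)$ is finite, and let $\bar v_i$ be the class of $v_i$ in degree $\nu_0$. Then $\sum_{i\leq r}X_i^{p^m}\bar v_i=0$ for all large $m$. The Moore determinant $\det(X_i^{p^{m+j}})_{1\leq i,j\leq r}$ is a product of non-zero $\F_p$-linear combinations of $X_1,\dots,X_r$, so it acts invertibly on $\gr\Sigma^{-1}V$. Thus every $\bar v_i$ vanishes, a contradiction. This proves the claim.

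The function $\phi_1$ is not constant, since $y(1)=0$ and the $y(g)$ span $\mathfrak u$. Its left translates therefore generate the algebra of functions on $\Gamma/\Gamma'$ for some proper open subgroup $\Gamma'$. This algebra preserves the left ideal $J$, so $J=\bigoplus_{g\in\Gamma/\Gamma'}g(J\cap\F[[\Gamma']])$. Hence $V=\Ind_{\Gamma'}^\Gamma(\F[[\Gamma']]v)$, and $\F[[\Gamma']]v$ is just infinite because $V$ is.
\end{proof}

\begin{prop}\label{aniso}
If $\bG$ is $\Qp$-simple and anisotropic, then every open subgroup $G$ of $\bG(\Qp)$ has a nowhere finite representation.
\end{prop}
\begin{proof}
Take $x$ small and put $\gamma:=\exp x$. The eigenvalues of $x$ on finite-dimensional $\g$-modules form a countable set; choose $c\in1+p^2\Zp$ with $\pm\log c$ outside it. Let
$$\Omega:=\{f\in C(G,\Qp): f(g\gamma)=cf(g)\text{ for all }g\},$$
with $G$ acting by left translation. This is admissible and non-zero. Suppose that $\Pi\subset\Omega\otimes E$ is non-zero and $Z(\g)$-finite, with unit ball $\Theta$. Evaluation at $1$ is a $\gamma$-eigenvector in $\Pi'$ with eigenvalue $c$, so $\Pi$ is infinite-dimensional. Its reduction is fixed by $\gamma$ and generates $(\Theta/\varpi\Theta)^\vee$. Hence, over a uniform open subgroup $\Gamma_0$, the latter module has a just infinite subquotient $V$ containing a non-zero $x$-fixed vector.

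Lemma~\ref{step} gives open subgroups $\Gamma_0\supsetneq\Gamma_1\supsetneq\cdots$ with $V\sim\Ind_{\Gamma_j}^{\Gamma_0}V_j$ for all $j$. Their intersection $\Gamma_\infty$ is not open, so its Lie algebra $\mathfrak l$ is proper. Identify $\g$ with its dual by the Killing form, and choose $0\neq\xi\in\mathfrak l^\perp$. Since $\bG$ is anisotropic, $\xi$ is semisimple. Note that $\mathfrak l$ has codimension at least $2$. Otherwise $\mathfrak l$ would normalize the line spanned by $\xi$, hence centralize $\xi$, whereas the centralizer of $\xi$ has codimension at least $2$. Let $\delta\geq1$ be the dimension of $V$.

Suppose that $\delta=1$. Let $e_n$ be the multiplicity of $V$ over $U_n:=\Gamma_0^{p^n}$. Since $\mm_{\Gamma_0}^{dp^n}\subset\mm_{U_n}\F[[\Gamma_0]]$, we have $e_n\leq dp^ne_0$. But $\Gamma_\infty U_n$ contains some $\Gamma_j$, so $V$ is equivalent over $U_n$ to a sum of $[\Gamma_0:\Gamma_\infty U_n]$ infinite-dimensional modules. Thus $e_n$ is at least a positive constant times $p^{2n}$, a contradiction.

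So $\delta\geq2$. Put $Q:=\Ext^{d-\delta}_{\F[[\Gamma_0]]}(V,\F[[\Gamma_0]])$, made into a left module by inversion. We use the following standard facts (see \cite[Ch.~III]{LvO}): $Q$ is non-zero; its formation commutes with restriction to, and induction from, open subgroups; its support over any uniform open subgroup lies in that of $V$; and for a finite-dimensional module only $\Ext^d$ is non-zero. As $d-\delta+1<d$, the last fact shows that $Q$ is unchanged if $V$ is replaced by an equivalent module. Hence $Q$ is induced from each $\Gamma_j$, and so surjects onto $\F[\Gamma_0/\Gamma_j]$.

Choose a basis $x_1,\dots,x_d$ of $\g$ such that $x_2,\dots,x_d$ span $\ker\xi$ and a final segment spans $\mathfrak l$. Some homogeneous invariant of positive degree does not vanish at $\xi$, and so involves a pure power of $x_1$. After multiplying $x_1$ by a large power of $p$, a multiple of this invariant satisfies the hypothesis of Proposition~\ref{casimir} with $i=1$. Take $b\gg0$. By \eqref{nilp} we have $u_1^nQ\subset\mm_H^{n+1}Q$ for some $n$, and the same holds for its quotients $\F[H/H\cap\Gamma_j]$. For large $j$ we have $H\cap\Gamma_j\subset(H\cap\Gamma_\infty)H_n$, and we deduce that $u_1^n$ lies in $\mm_H^{n+1}+\F[[H]]\mm_{H\cap\Gamma_\infty}$. But $H\cap\Gamma_\infty$ is the uniform group attached to the final segment of the basis, so the second summand is spanned topologically by the ordered monomials which involve that segment. This is a contradiction.
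\end{proof}

\section{Main result}

Until the end of the proof of Theorem~\ref{main}, $\bG$ is adjoint, $\Qp$-simple and of $\Qp$-rank one. Let $G^+$ be the image in $G$ of the $\Qp$-points of the simply connected cover; it is open, normal and of finite index. We fix notation for its action on the Bruhat--Tits tree \cite{Tits}. Let $S$ be a maximal split torus, and let $K_1,K_2\subset G^+$ be the stabilizers of two adjacent vertices of its apartment. Put $I:=K_1\cap K_2$ and $n_i:=[K_i:I]\geq3$, numbered so that $n_1\geq n_2$. Then $G^+=K_1*_IK_2$ \cite[I.4.1]{Serre}.

Choose $s_i\in K_i$ normalizing and inverting $S$. The element $t:=s_1s_2$ centralizes $S$. Let $N$ and $\Nbar$ be the unipotent radicals contracted by $t$ and $t^{-1}$ respectively, and write $I=N_0M_0\Nbar_0$ for the Iwahori decomposition, where $M_0$ centralizes $S$. We put
$$I_j:=I\cap t^jIt^{-j}=(t^jN_0t^{-j})M_0\Nbar_0\qquad(j\geq0).$$
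Fix $0\neq x\in\Lie S$. We choose representatives $k_j$ for $I\backslash K_1$ and $k_j'$ for $I\backslash K_2$, with $k_0=k_0'=1$, $k_1=s_1^{-1}$ and $k_1'=s_2^{-1}$, and we put $w_j:=k_2^{-1}k_j'^{-1}$ for $j=1,2$.

\begin{lemma}\label{generic}
The representatives $k_2,k_2'$ can be chosen so that the elements $\Ad(w^{-1})x$ span $\g$ as $w$ runs over a finite set $\mathcal W$ of words in $w_1,w_2$.
\end{lemma}
\begin{proof}
It suffices that $\Ad w_1$ and $\Ad w_2$ generate the same algebra as $\Ad G$, since this algebra acts irreducibly on $\g$. That is a Zariski open condition on $(w_1,w_2)$. It is non-empty, because a semisimple Lie algebra is generated by two elements \cite{Kur}, which we may scale and exponentiate. As $k_2$ and $k_2'$ vary in their cosets, $(w_1,w_2)$ covers an open, hence Zariski dense, subset of $G\times G$.
\end{proof}

Let $R$ be an integer greater than twice the length of every word in $\mathcal W$. Scale $x$ so that $\gamma:=\exp x$ lies in $M_0$ and $\gamma_w:=w^{-1}\gamma w$ lies in $I$ for all $w\in\mathcal W$. The group $G^+$ is generated by $N$ and $\Nbar$, and so has no proper open normal subgroup. A finite-dimensional continuous representation of $G^+$ is therefore determined by its $\g$-action, and there are countably many of them over $\overline{\mathbb Q}_p$. Choose $0\neq z\in p\Zp$ such that $z^{-R}$ is not an eigenvalue of $k_2^{-1}+k_2'^{-1}$ on any of them. Put $\lambda:=z^{-R-1}$ and $r:=n_2$.

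We now construct $\Omega$. Let $K_1$ and $K_2$ act by left translation on
$$\Omega_1:=C(K_1,\Qp^r),\qquad\Omega_2:=C(K_2,\Qp^r)\oplus C(K_2,\Qp^{n_1-n_2}).$$
As representations of $I$, both are isometric to $C(I,\Qp^r)^{n_1}$. For $\theta\in\Omega_1$ we take the coordinates $\theta_j(h):=\theta(hk_j)$. For $\eta\in\Omega_2$ we take $\eta_j(h):=\eta(hk_j')$, $0\leq j<n_2$, on the first summand, and any coordinates on the second. Define $B$ on $C(I,\Qp^r)$ by $(Bf)(h):=f(h\gamma)-f(h)$. Let $\alpha:\Omega_2\to\Omega_1$ and its inverse $\beta$ be the identity on all coordinates after the third, and be given on the first three by
\begin{align*}
\alpha\eta&=\bigl(\eta_0,\ \lambda B\eta_0-\eta_1-z^{-1}(B-1)\eta_2,\ \lambda z\eta_0-\eta_2\bigr),\\
\beta\theta&=\bigl(\theta_0,\ \lambda\theta_0-\theta_1+z^{-1}(B-1)\theta_2,\ \lambda z\theta_0-\theta_2\bigr).
\end{align*}
These maps are $I$-equivariant. Letting $k'\in K_2$ act on $\Omega_1$ as $\alpha k'\beta$, we obtain an admissible Banach representation $\Omega$ of the amalgam $G^+$.

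Write $\Omega^0:=C(K_1,\OO^r)\subset\Omega\otimes E$ and $e(\theta):=\theta(1)$. Thus $e(k^{-1}\theta)=\theta(k)$ for $k\in K_1$. We put $\tilde t:=\lambda^{-2}t$, and $\tilde w:=\lambda^{-2n}w$ if $w$ is a word of length $n$ in $w_1,w_2$. Finally, define $A$ on $C(I,\F^r)$ by
$$(Af)(h):=\begin{cases}f(t^{-1}ht\gamma^{-1})-f(t^{-1}ht)&\text{if }h\in I_1,\\0&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{formulas}
\begin{enumerate}
\item[(i)] $\Omega\otimes E$ has no non-zero finite-dimensional subrepresentation.
\item[(ii)] The operators $\tilde t,\tilde w_1,\tilde w_2$ preserve $\Omega^0$, and for $\theta\in\Omega^0$ we have
$$e(\tilde t\theta)\equiv e((\gamma-1)\theta),\qquad e(\tilde w_j\theta)\equiv z^je(\theta)\pmod{z^R}.$$
\item[(iii)] If $\theta\in\Omega^0/\varpi$, then $\tilde t\theta$ depends only on $\theta|_I$, and $(\tilde t\theta)|_I=A(\theta|_I)$.
\end{enumerate}
\end{lemma}
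\begin{proof}
Evaluating the third coordinate of $\beta\theta$ at $1$ gives $e\circ(k_2^{-1}+k_2'^{-1})=z^{-R}e$. Since $e$ is non-zero on every non-zero subrepresentation, (i) follows from the choice of $z$.

The maps $\tilde\alpha:=\alpha/\lambda$ and $\tilde\beta:=\beta/\lambda$ are integral, and modulo $z^R$ we have
$$\tilde\alpha\eta\equiv(0,B\eta_0,z\eta_0,0,\dots),\qquad\tilde\beta\theta\equiv(0,\theta_0,z\theta_0,0,\dots).$$
Now $\tilde t\theta=s_1\tilde\alpha\eta$, where $\eta:=s_2\tilde\beta\theta$. As $s_2^{-1}\gamma=\gamma^{-1}s_2^{-1}$, we find that
$$e(\tilde t\theta)\equiv\eta_0(\gamma)-\eta_0(1)\equiv\theta(\gamma^{-1})-\theta(1).$$
In the same way $e(\tilde w_j\theta)\equiv z(\tilde\beta\theta)_j(1)\equiv z^j\theta(1)$. This proves (ii).

Work now modulo $\varpi$. Then $\tilde\beta\theta$ depends only on $\theta_0$. The function $\tilde\alpha\eta$ is supported on $Is_1^{-1}$, while $\eta_0$ and $B\eta_0$ are supported on $I\cap s_2Is_2^{-1}$. So if $h\in I$ and $(\tilde t\theta)(h)\neq0$, then $s_1^{-1}hs_1\in s_2Is_2^{-1}$, that is, $h\in I_1$. For $h\in I_1$ we have $(\tilde t\theta)(h)=e(\tilde t\cdot t^{-1}h^{-1}t\cdot\theta)$, and (ii) gives the stated value.
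\end{proof}

If $\Pi$ is a subrepresentation of $\Omega\otimes E$, we put $\Theta:=\Pi\cap\Omega^0$ and $\Tbar:=\Theta/\varpi\Theta\subset\Omega^0/\varpi$. Let $Y_0$ be the space of those restrictions $\theta|_I$, for $\theta\in\Tbar$, which are right $\Nbar_0$-invariant. It is stable under $I$ and $A$.

\begin{lemma}\label{nilpotent}
If $\Pi$ is $Z(\g)$-finite, then $A$ is nilpotent on $Y_0$.
\end{lemma}
\begin{proof}
Suppose not, and let $Y_{j+1}$ be the $I$-span of $AY_j$. These spaces are non-zero and decrease, so by admissibility they stabilize at some $Y\neq0$. The space $AY$ is $I_1$-stable and consists of functions supported on $I_1$. Thus $Y=\bigoplus_{h\in I/I_1}hAY$, and $1_{I_1}Y=AY$. Since $1_{I_{j+1}}Af=A(1_{I_j}f)$, induction shows that $1_{I_j}Y\subset Y$ for all $j$.

Let $Z:=Y|_{M_0}$, a non-zero admissible representation of $M_0$. For $\varphi\in Z$ define $\tilde\varphi(nm\bar n):=\varphi(m)$, a function on $I$. Then $\tilde\varphi\in Y$. Indeed, if $\varphi=f|_{M_0}$ with $f\in Y$, and $j$ is so large that $t^jN_0t^{-j}$ fixes $f$, then $\tilde\varphi$ is the sum of the translates of $1_{I_j}f$ by $N_0/t^jN_0t^{-j}$.

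Let $\iota$ be the automorphism of $C(M_0,\F^r)$ given by conjugation by $t$. Since $\gamma$ is central in $M_0$, the equality $1_{I_1}Y=AY$ gives $Z=\iota((\gamma-1)Z)\subset\iota(Z)$. But $\iota$ preserves the finite-dimensional spaces of invariants under characteristic open subgroups of $M_0$, so $\iota(Z)=Z$. Hence $(\gamma-1)Z=Z$.

Write $\Lie M_0=\Qp x\oplus\mathfrak c$ as a sum of ideals, and choose a uniform open subgroup $M_1=\gamma^{\Zp}\times M'$ of $M_0$ with $\Lie M'=\mathfrak c$. Apply Lemma~\ref{AR} to the surjection $\gamma-1:Z\to Z$. We obtain a constant $c$ and vectors $\varphi_0,\varphi_1,\ldots\in Z$ such that
$$\varphi_0\neq0,\qquad(\gamma-1)\varphi_{j+1}=\varphi_j,\qquad\mm_{M_1}^{1+cj}\varphi_j=0 .$$
Choose $a$ with $p^a\geq c$.

We form an ordered basis of $\g$ from a basis of $\Lie N$, the element $x$, a basis of the Lie lattice of $(M')^{p^a}$, and a basis of $\Lie\Nbar$. A nilpotent element of $(\Lie\Nbar)^\perp=\Lie M_0\oplus\Lie\Nbar$ is orthogonal to $x$ for the Killing form, and this remains true over $\overline{\mathbb Q}_p$. By the Nullstellensatz, $\mathcal N$ contains a homogeneous element which is congruent to a power of $x$ modulo $(\Lie\Nbar)S(\g)$. After dividing the basis of $\Lie\Nbar$ by a large power of $p$, this element satisfies the hypothesis of Proposition~\ref{casimir}.

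Let $H\subset I$ be the group attached to this basis and to some $b\gg0$, and put $u:=\gamma^{p^b}-1$. The space $Y':=Y|_{HM_0}$ is an $H$-subquotient of $\Tbar$. By \eqref{nilp} there is an $n$ such that $u^n$ kills $Y'[\mm_H^{n+1}]$.

Put $\varphi:=\varphi_{np^b}$ and $M_H:=\gamma^{p^b\Zp}\times(M')^{p^{a+b}}$. Then $u^n\varphi=\varphi_0\neq0$ and $u^{n+1}\varphi=0$. For $i\leq n$ the vector $u^i\varphi$ is killed by $\mm_{M_1}^{1+c(n-i)p^b}$. The augmentation ideal of $(M')^{p^{a+b}}$ lies in $\mm_{M_1}^{p^{a+b}}$, so its $(n+1-i)$-th power kills $u^i\varphi$. Therefore $\mm_{M_H}^{n+1}\varphi=0$.

For $m_0\in M_0$, the function $h\mapsto\tilde\varphi(hm_0)$ on $H$ depends only on the $M_H$-coordinates of $h$. It is thus orthogonal to every ordered monomial of degree greater than $n$. This says that $\tilde\varphi|_{HM_0}$ lies in $Y'[\mm_H^{n+1}]$. It is then killed by $u^n$, contradicting $u^n\varphi\neq0$.
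\end{proof}

\begin{thm}\label{main}
The representation $\Omega$ of $G^+$ is nowhere finite.
\end{thm}
\begin{proof}
Let $\Pi\subset\Omega\otimes E$ be $Z(\g)$-finite. By Lemma~\ref{formulas}(i), it is enough to show that $\Tbar$ is finite-dimensional. Fix a uniform open subgroup $H\subset I$ which is normal in $K_1$. The constants $C_i$ below do not depend on $n\geq1$.

We first claim that $\tilde t^{\,C_1n}$ kills $(\Theta/z^R\Theta)^{H_n}$. Let $\theta\in\Tbar^{H_n}$. The function $\theta|_I$ is right $H_n$-invariant, so $A^j(\theta|_I)$ lies in $Y_0$ as soon as $t^{-j}\Nbar_0t^j\subset H_n$. This happens for a $j$ bounded linearly in $n$. By Lemmas~\ref{nilpotent} and~\ref{formulas}(iii), $\tilde t^{\,C_0n}$ kills $\Tbar^{H_n}$. Moreover, there is a $c$ such that $\tilde t$ carries $H_n$-invariants to $H_{n+c}$-invariants. So if $\theta\in(\Theta/\varpi^l\Theta)^{H_n}$, then $\tilde t^{\,C_0n}\theta=\varpi\theta'$, where $\theta'\in\Theta/\varpi^{l-1}\Theta$ is fixed by $H_{n+cC_0n}$. The claim follows by induction on $l$.

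Now let $\theta\in(\Theta/z^R\Theta)^{H_n}$ and $w\in\mathcal W$. Applying the claim to $\tilde w\theta$, we see that $\tilde t^{\,m}\tilde w\theta=0$ for $m\geq C_2n$. As $t$ commutes with $\gamma$, Lemma~\ref{formulas}(ii) gives
$$0=e(\tilde t^{\,m}\tilde w\theta)=e((\gamma-1)^m\tilde w\theta)=e(\tilde w(\gamma_w-1)^m\theta)=z^{a}e((\gamma_w-1)^m\theta)$$
in $(\OO/z^R)^r$, for some $a<R$. Let $V_n$ be the image of $(\Theta/z^R\Theta)^{H_n}$ in $\Tbar$, and let $p^i$ be the least power of $p$ which is at least $C_2n$. Taking $m=p^i$, we find that $e\circ\gamma_w^{p^i}=e$ on $V_n$.

The stabilizer of $e|_{V_n}$ in $K_1$ is a closed subgroup. By Lemma~\ref{generic} the $\log\gamma_w$ span a lattice in $\g$, so for large $n$ this stabilizer contains $H_{i+C_3}$. This subgroup is normal in $K_1$, and the $K_1$-translates of $e$ separate the points of $V_n$. Hence $H_{i+C_3}$ acts trivially on $V_n$. On the other hand, $V_n$ contains $\Tbar^{H_{n-C_4}}$ by Lemma~\ref{AR}. Since $i$ grows logarithmically in $n$, we have $\Tbar^{H_{j+1}}=\Tbar^{H_j}$ for all large $j$. Thus $\Tbar$ is finite-dimensional.
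\end{proof}

From here on $\bG$ is an arbitrary connected reductive group over $\Qp$.

\begin{cor}\label{small}
If $\bG^{\mathrm{ad}}$ has a $\Qp$-simple factor $\bG_1$ of rank at most one, then $G$ has a nowhere finite representation on which its centre acts trivially.
\end{cor}
\begin{proof}
Let $G_1^+\subset\bG_1(\Qp)$ be the image of the $\Qp$-points of the simply connected cover. Its preimage $G'$ in $G$ is open of finite index and surjects onto it. Proposition~\ref{aniso} or Theorem~\ref{main} provides a nowhere finite representation $\Omega$ of $G_1^+$. Inflate it to $G'$ and consider $\Ind_{G'}^G\Omega$. After extension of scalars, evaluation at $1$ maps any non-zero subrepresentation onto a non-zero subrepresentation of $\Omega\otimes E$. If the former were $Z(\g)$-finite, the latter would be $Z(\Lie\bG_1)$-finite.
\end{proof}

\begin{cor}\label{all}
If $\bG$ is not a torus, then $G$ has a nowhere finite representation.
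\end{cor}
\begin{proof}
By Corollary~\ref{small} we may assume that $\bG$ has semisimple rank at least two. Let $P=LN$ be a parabolic subgroup whose Levi factor has semisimple rank one, with opposite $\Pbar=L\Nbar$. Let $\sigma$ be the representation of $L$ given by Corollary~\ref{small}. Choose a compact open $K$ with $G=\Pbar K$, an element $a$ of the split centre of $L$ which strictly contracts $N$, and a compact open $N_0\subset N\cap K$ with $aN_0a^{-1}\subset N_0$.

Let $v$ span the top exterior power of $\Lie\Nbar$ inside $\bigwedge^{\dim N}\g$. The line $\Qp v$ has stabilizer $\Pbar$, which acts on it by a character $\omega$. It is the eigenspace of $a^{-1}$ for the unique eigenvalue of least absolute value. Choose a $K$-invariant norm with $\|v\|=1$. For $k$ in the compact set $K':=K\smallsetminus\Pbar N_0$, the vector $k^{-1}v$ stays away from $\Qp v$. So, after replacing $a$ by a power, we have $\|a^{-1}k^{-1}v\|>|\omega(a)|^{-1}$ for all $k\in K'$. Write $ka=\bar nlk'$, with $k'\in K$ and with $l$ in a fixed compact subset of $L$. Then $k'\in K'$, and the inequality says that $\val\omega(l)>\val\omega(a)$.

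Put $\chi:=\zeta^{\val\omega}$, with $0\neq\zeta\in p\Zp$. The continuous induction $\mathcal I:=\Ind_{\Pbar}^G(\sigma\otimes\chi)$ is admissible. Write $\mathcal I=\mathcal D\oplus\mathcal D'$, where $\mathcal D=C(N_0,\sigma)$ consists of the functions supported on $\Pbar N_0$, and $\mathcal D'$ of those vanishing there. Give these the supremum norms over $N_0$ and $K'$. The operator $T:=\chi(a)^{-1}a$ preserves $\mathcal D$, on which it acts by $f\mapsto f(a^{-1}\cdot a)$, extended by zero. By the previous paragraph, its component $\mathcal D'\to\mathcal D'$ has norm less than $1$ if $\zeta$ is small enough. Fix such a $\zeta$, and rescale the norm on $\mathcal D'$ so that the component $\mathcal D'\to\mathcal D$ has norm at most $1$.

Extend scalars to $E$, and let $W\neq0$ be a subrepresentation of $\mathcal I$. We claim that $1_{N_0}\otimes f(1)\in W$ for every $f\in W$. Fix $\epsilon>0$, and let $\sigma_\epsilon$ be the quotient of $\sigma$ by the closed ball of radius $\epsilon$. Consider the elements of $W$ whose $\mathcal D'$-component has norm at most $\epsilon$. Their $\mathcal D$-components form a subgroup $\mathcal S\subset C(N_0,\sigma_\epsilon)$, which is stable under $N_0$ and $T$. If $\mathcal A\subset\sigma_\epsilon$ is the group of constants in $\mathcal S$, then $C(N_0,\mathcal A)\subset\mathcal S$. Equality holds. Otherwise, as $N_0$ is pro-$p$, the quotient would contain a non-zero constant of $C(N_0,\sigma_\epsilon/\mathcal A)$, and this would lift to a constant in $\mathcal S$. For large $j$ the function $T^jf$ contributes to $\mathcal S$, and $(T^jf)(1)=f(1)$. So $f(1)\in\mathcal A$, and $1_{N_0}\otimes f(1)$ lies within $\epsilon$ of $W$. As $W$ is closed, the claim follows.

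Thus $W$ contains $1_{N_0}\otimes\sigma'$, where $\sigma'\neq0$ is the subrepresentation of $\sigma$ obtained as the closure of $\{f(1):f\in W\}$. In particular, evaluation at $1$ maps $W^{\la}$ onto $(\sigma')^{\la}$. It intertwines the actions of $Z(\g)$ and $Z(\Lie L)$ through the Harish-Chandra homomorphism, which is finite. So if $W$ were $Z(\g)$-finite, then $\sigma'$ would be $Z(\Lie L)$-finite, contrary to the choice of $\sigma$.
\end{proof}

We recall the main result of Dospinescu and Schraen \cite[Thm.~1.1]{DS}. A topologically irreducible admissible Banach or locally analytic representation has a finite-dimensional algebra of continuous endomorphisms. This algebra is $E$ if the representation is absolutely irreducible. In general, after a finite extension of scalars the representation becomes a finite sum of absolutely irreducible ones.

\begin{cor}\label{final}
For a connected reductive group $\bG$ over $\Qp$ the following are equivalent, where $\Pi$ runs over the absolutely irreducible admissible Banach representations of $G$ over all finite extensions of $\Qp$:
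\begin{itemize}
\item[(i)] $\bG$ is a torus;
\item[(ii)] every $\Pi$ has an infinitesimal character;
\item[(iii)] every $\Pi^{\la}$ has finite length;
\item[(iv)] every $\Pi$ is $Z(\g)$-finite.
\end{itemize}
\end{cor}
\begin{proof}
If $\bG$ is a torus, then $\Pi$ is a character by \cite{DS}, so (i) implies (ii) and (iii). Clearly (ii) implies (iv). Since $Z(\g)$ acts by continuous $G$-endomorphisms, \cite{DS} shows that (iii) also implies (iv).

Suppose that $\bG$ is not a torus, and let $\Omega$ be as in Corollary~\ref{all}. Its dual is noetherian, so $\Omega$ has an irreducible subrepresentation. By \cite{DS}, some $\Omega\otimes E$ then has an absolutely irreducible subrepresentation. This is not $Z(\g)$-finite, so (iv) fails.
\end{proof}

\begin{remark}
If $\bG^{\mathrm{ad}}$ has an anisotropic factor, then $\Pi$ may be taken to factor through a compact group, and so to be unitary. When all the factors are isotropic we make no claim of unitarity, and for $\GL_2(\Qp)$ a unitary example is impossible by \cite{Dos}. Our method does not decide the conjecture for unitary representations of a group such as $\GL_3(\Qp)$.
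\end{remark}

\end{document}
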